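# A Poly-Log-Log Solution for Dynamic Strings under Substitutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to maintain a string of length $n$ whose symbols can be overwritten, while testing substrings for equality and finding the longest common prefix of two suffixes. The best known solutions take $O(\log n)$ time per operation, which is optimal if strings can also be split and concatenated [Gawrychowski et al., SODA 2018]. We show that substitutions are exponentially cheaper. Our data structure takes linear expected space and construction time, and supports substitutions and both queries in $(\log\log n)^{O(1)}$ expected amortized time. Its answers are always correct. The problem contains dynamic predecessor search, so the bound is optimal up to the exponent. The result extends to collections of strings that grow and shrink at their ends, to comparisons with reversed or complemented substrings, and to circular strings and their omega extensions.

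## 1 Introduction

Suppose that a string changes over time, and that between changes we must decide whether two of its substrings are equal, or compute the longest common prefix (LCP) of two of its suffixes. The second query is also called a longest common extension. On a static string both queries take constant time after linear preprocessing. Their dynamic versions are a basic subroutine of algorithms on changing texts.

The problem has mostly been studied in the general setting of *dynamic strings*, where a collection of total length $N$ is modified by splits and concatenations. After the first solution, by Sundar and Tarjan [24], Mehlhorn et al. [20] obtained polylogarithmic update time. Alstrup et al. [2] reduced it to $O(\log N\log^* N)$, and Gawrychowski et al. [10] to $O(\log N)$, both with high probability (whp). Gawrychowski et al. also proved a matching lower bound. Kempa and Kociumaka [17] gave a deterministic solution with $\log^{1+o(1)}N$ time per operation.

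Lipták, Masillo and Navarro [19] showed that a simple structure comes close to these bounds. Their splay trees with fingerprints support updates and equality in $O(\log n)$ amortized time on strings of length $n$, and find an LCP of length $\ell$ in $O(\log n+\log^2\ell)$ amortized time. The answers are correct whp. Kaneda et al. [13] made these bounds worst-case and the structure persistent. Albert [1] studied the problem in parallel.

These solutions keep a tree or a hierarchy of parsings over the string, and changing one symbol affects all of its logarithmically many levels. The lower bound of [10], however, relies on cutting and pasting. It does not cover the most basic update, the *substitution* of one symbol by another. Even so, we know of no solution that supports both substitutions and LCP queries in $o(\log n)$ time, and applications that use only substitutions rely on the general structure (e.g., [7, Thm. 3.1]).

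**Our contribution.** We show that the logarithm can be avoided as long as symbols stay in place.

**Theorem 1.** *A string of length $n$ over the alphabet $[0..n^{O(1)}]$ can be maintained in $O(n)$ expected words of space, so that the construction and any $m$ substitutions and LCP queries take $O(n)+m(\log\log n)^{O(1)}$ expected time. All answers are correct.*

Only the exponent can be improved. For a bit vector $x$ of length $n$, an LCP query on the string $x\,1\,0^{n+1}$ finds the next 1 after any position of $x$. This is successor search in a universe of size $n$, whose complexity with $\Theta(\log n)$-bit words is $\Theta(\log\log n)$, even with randomization [21].

Our solution distinguishes frequent substrings from rare ones.

- A substring with polylogarithmically many disjoint occurrences probably has one inside a sparse random sample of the string. Updates hit the sample so seldom that we can afford to store it in a structure with slow updates and fast queries.
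- For rare substrings we introduce a parsing whose height is logarithmic in the *number of occurrences*, rather than in the length. Its height is therefore $O(\log\log n)$.

The main difficulty is that an update has no time to find out which substrings are frequent, or to cut equal substrings at equal places. We let the queries discover equalities, and we record them in classes of matching intervals. When a class becomes large, one of its members lies in the sample, and all its members are replaced by pointers to that one.

Several ingredients have precedents. Representing a text by pointers into a reference appears in [3, 4]. Remembering the equalities found by queries is used by Gawrychowski et al. [11] and by Potępa [22]. Our parsing by frequency is in the spirit of heavy paths [23]. The structure for the sample adapts restricted recompression [12, 5, 18] and synchronizing sets [16, 17].

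**Operations supported.** In the terminology of [19], we support the following on a collection of total length $N$. Each takes $(\log\log N)^{O(1)}$ expected amortized time.

- `make-string` and `retrieve` (per symbol), and `access`.
- `substitute` at any position, and `insert` and `delete` at either end of a string.
- `equal` and `lcp`, including lexicographic comparison. The arguments may be read backwards, through a fixed symbol mapping, or circularly.

The other updates of [19] cannot be supported this fast; see Section 5.

## 2 Basic concepts

**Strings.** We index from 0 and write $X[a..b)=X[a]\cdots X[b-1]$. The length of the longest common prefix of $X$ and $Y$ is $\mathrm{lcp}(X,Y)$, and $X^\omega=XXX\cdots$. A string $X$ has *period* $p$ if $X[i]=X[i+p]$ whenever both are defined. By the lemma of Fine and Wilf [8], a string of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.

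**Model.** We use the word RAM with $\Theta(\log n)$-bit words, assume that $n$ is large, and write $L=\lceil\log\log n\rceil$. Dictionaries take $O(1)$ expected amortized time. Predecessor and successor searches on dynamic subsets of $[0..n]$ take $O(L)$ expected amortized time in linear space [25].

The sequence of operations is fixed independently of our random choices. Since our answers are exact, this covers users who choose each operation from the previous answers.

**Persistent strings.** We use the following result only in the slow part of our structure.

**Lemma 2** (Gawrychowski et al. [10])**.** *A growing collection of strings of total length $N$ can be maintained so that equal strings have equal identifiers, and the lcp of two members is found in $O(1)$ time. Adding an explicit string $X$ takes $O(|X|+\log N)$ time whp. Adding the concatenation of two members, or a prefix or suffix of one, takes $O(\log N)$ time whp. The answers are always correct.*

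We will have $N=n^{\Theta(1)}$, where a dummy string built by doubling ensures $N\ge n$.

**Phases and failures.** We rebuild everything after every $n$ operations, so it suffices to analyze one such *phase*. If a time bound of Lemma 2 is exceeded, or if the search at the end of Section 4.5 fails, we finish the phase by comparing symbols directly. This costs $O(n^2)$ time and happens with probability $O(n^{-2})$, so it affects neither correctness nor the expected time.

## 3 Two auxiliary data structures

### 3.1 Sequences of rare names

**Lemma 3.** *Let $[0..n)$ be partitioned into segments, initially one. Each segment has a name of $O(1)$ words that determines its length, and no name is ever shared by more than $F\ge2$ segments. With $h=\log F$, we can:*

1. *replace at most $g$ consecutive segments by at most $g$ others, in $O((g+h)h^3L)$ expected time;*
2. *given two segments, find the total length of the longest common prefix of the name sequences that start at them, in $O(hL)$ expected time.*

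The rest of this subsection proves the lemma.

**Windows.** A *span* is a nonempty sequence of consecutive segments. Its *content* is its sequence of names, and its *frequency* is the number of spans with that content.

Let $F_0=F$, and draw $F_{r+1}$ uniformly from the integers between $\lfloor F_r/2\rfloor$ and $\lfloor 3F_r/4\rfloor$. There are more than $F_r/4$ choices. The thresholds reach 0 after $O(h)$ steps and never change.

The *windows* of level 0 are the single segments. For every two consecutive windows of level $r$, the span from the start of the first to the end of the second is a *candidate* of level $r+1$. A candidate is a window of level $r+1$ if its frequency is at most $F_{r+1}$. Otherwise it is *rejected*.

Windows may overlap or leave gaps. By induction, the starts and the ends of the candidates of a level are both strictly increasing. The following properties hold in every state.

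**(a)** *A span of $g$ segments meets at most $g+r$ candidates of level $r$.* The windows of one level that meet it are consecutive. If there are $c$ of them, at most $c+1$ candidates of the next level meet it.

**(b)** *Whether a span is a candidate, or a window, of level $r$ depends only on its content.* This follows by induction. A span is a candidate of level $r+1$ exactly when it contains precisely two windows of level $r$, one as a prefix and the other as a suffix.

**(c)** *If two windows of level $r$ have equal contents and both begin rejected candidates, then those candidates have equal contents.* A window begins at most one candidate. Two different rejected contents would thus give the window frequency at least $2(F_{r+1}+1)>F_r$.

**Naming.** The *key* of a candidate consists of the names of its two windows and the distance between their starts. Each level has a dictionary that stores, for every key, the list of candidates with that key and its size. The *name* of a candidate is the address of this entry.

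Two candidates of a level have equal keys if and only if they have equal contents. We use induction on the level. Equal contents give equal keys by (b), and the converse is clear at level 1.

For the converse at level $r+1\ge2$, let the pairs of windows $(A,B)$ and $(A',B')$ have equal keys. All the candidates of level $r$ strictly between $A$ and $B$, or between $A'$ and $B'$, are rejected. Walk along them from the second windows of $A$ and $A'$. By (c), the two walks see equal contents. As the distances are equal, they reach $B$ and $B'$ at the same step, so the two contents agree.

By (b), the size of a list is therefore the frequency of its candidates.

A window is a *stop* if it does not begin a rejected candidate. In particular, the last window of a level is a stop. For each level we keep the starts of the windows, and those of the stops, in predecessor structures.

**Queries.** If the two given segments have different names, the answer is 0. Otherwise, let $E$ and $E'$ be the longest spans with equal contents that start at them. By (b), every window $P$ inside $E$ has a copy $P'$ inside $E'$.

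Given such a $P$, find the first stop at or after $P$ and the first stop at or after $P'$. Let $\mathrm{skip}(P)$ advance both windows by the smaller of the two distances. By repeated use of (c), the result is again a window inside $E$, and either it or its copy is a stop.

The procedure $\mathrm{extend}(r,P)$ takes a window $P$ of level $r$ inside $E$ and returns the last such window.

1. Set $P\gets\mathrm{skip}(P)$.
2. If $P$ and $P'$ begin windows of level $r+1$ with equal names, apply $\mathrm{extend}(r+1,\cdot)$ to the one that $P$ begins. Let $P$ be the second window of the result, and set $P\gets\mathrm{skip}(P)$.
3. Return $P$.

At step 3, one of $P,P'$ is a stop. They do not begin equal windows of level $r+1$, because the recursive call, if made, returned the last one inside $E$. So they do not begin candidates with equal contents, and the window after $P$ is not inside $E$.

A call at level 0 thus finds the end of $E$, with $O(1)$ searches per level.

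**Updates.** We proceed from the lowest level upwards. Given the windows of level $r$ that appeared, disappeared or were renamed, we recompute the $O(1)$ candidates next to each. We modify only those whose span or key has changed. Then we traverse every list whose size has crossed $F_{r+1}$, and change the status of its candidates.

To bound the work, compare the states before and after the update. A *flip* of level $r$ is a span that avoids the replaced interval, is a candidate of level $r$ in both states, and is a window of that level in only one.

Suppose a span avoids the replaced interval and contains no flip of level at most $r$. By induction on $r$, it has the same status and name at level $r$ in both states. Hence every candidate that we modify or traverse meets the replaced interval or contains a flip. By (a), with $f$ flips in total there are $O(g+h+hf)$ such candidates per level.

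Now fix $F_0,\dots,F_r$ with $F_r>0$. This determines the candidates of level $r+1$ in both states. Consider a content $W$ that is a candidate in both. Let $d_W$ count its occurrences, in the two states together, that meet the replaced interval. By (a), $\sum_W d_W\le2(g+r+1)$.

The frequency of $W$ changes by at most $d_W$. So $F_{r+1}$ separates its two values with probability at most $4d_W/F_r$. When this happens, $W$ causes at most $F_r$ flips, because it begins with a window of level $r$. The expected number of flips of level $r+1$ is therefore at most $8(g+r+1)$.

Thus $\mathbb E[f]=O(h(g+h))$, and an update handles $O((g+h)h^3)$ candidates in expectation. This proves Lemma 3. ∎

### 3.2 An archive with slow updates

**Lemma 4.** *There is a constant $c$ with the following property. Let a string $U$ of length at most $n$ undergo at most $n$ substitutions, each creating a new version. With $O(\log^c n)$ expected time per initial symbol and per substitution, we can return any symbol of any version, and the lcp of any two suffixes of any two versions, in $O(L^2)$ expected time.*

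We use a known parsing [5, 18] and prove the properties we need.

**The parsing.** Let
$$\lambda_k=\lfloor(8/7)^{\lceil k/2\rceil-1}\rfloor,\qquad \alpha_k=\lambda_1+\dots+\lambda_k=\Theta(\lambda_k).$$
Let $B_0=\{0,\dots,|U|\}$. The *phrases* of level $k$ are the substrings between consecutive elements of $B_k$.

Round $k$ obtains $B_k$ from $B_{k-1}$. Call a phrase *short* if its length is at most $\lambda_k$. The round removes the boundary between short phrases $X$ and $Y$ in two cases:

- $k$ is odd and $X=Y$;
- $k$ is even, $g_k(X)=0$ and $g_k(Y)=1$.

Here $g_k$ assigns independent random bits to strings, and all versions share it.

By induction, for $\alpha_k\le b\le|U|-\alpha_k$, whether $b\in B_k$ depends only on $U[b-\alpha_k..b+\alpha_k)$. Likewise, a substitution changes $B_k$ only within distance $\alpha_k$.

We next claim that an interval of length $\ell$ contains at most $2+4\ell(7/8)^t$ elements of $B_{2t}$ in expectation. This is clear for $t=0$.

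After round $2t-1$, adjacent short phrases are different. Indeed, the earlier parsing inside a phrase depends only on its text. Equal neighbors would thus be powers of the same short phrase, and would have been merged.

Suppose the interval contains $\beta$ elements of $B_{2t-1}$. At least $\beta-2-2\ell(7/8)^{t-1}$ of them separate two short phrases, and each of these is removed with probability $1/4$. Since $B_{2t-1}\subseteq B_{2t-2}$, the expected number that remain is at most
$$\tfrac34\left(2+4\ell(7/8)^{t-1}\right)+\tfrac12+\tfrac12\ell(7/8)^{t-1}=2+4\ell(7/8)^t .$$
In particular, an interval of length $O(\lambda_k)$ contains $O(1)$ expected elements of $B_{k-1}$ and of $B_k$.

**Anchors.** Let $\ell_k=5\alpha_k$, $X=U[i..i+\ell_k)$, and $M=\{i+\alpha_k,\dots,i+4\alpha_k\}$. Take the largest $j\le k$ with $B_j\cap M\neq\emptyset$. The *anchor* of $X$ is $\min(B_j\cap M)$.

If $j<k$, then $M$ lies inside a phrase that was formed in round $j+1$ and is longer than $3\alpha_k$. This phrase is too long to be a pair, so it is a power of a short phrase $Y$, its *root*. It is also too long to be merged in any later round up to $k$. The set $B_j\cap M$ consists of starts of copies of $Y$, and has at least two elements.

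For every $j\le k$, the offsets of $B_j\cap M$ depend only on the string $X$. So $X$ determines the offset of its anchor, whether it has a root, and the root itself.

**Records.** For each $k$ with $\ell_k\le|U|$ and each $t\ge0$, consider the interval $W=[t\ell_k..(t+1)\ell_k+\ell_{k+1})$, clipped to $U$. Its *record* stores:

- the elements of $B_k$ in $W$;
- for each phrase of level $k$ that covers more than $3\alpha_k$ symbols of $W$: its root $Y$, the start of its copies modulo $|Y|$, and the maximal interval $[e..f)\subseteq W$ to which this periodicity extends;
- for each listed boundary, and each such $e$ and $f$: the identifiers (Lemma 2) of the part of $U[W]$ to its right and of the reversed part to its left.

A record has $O(1)$ expected size. We keep $U$ and its reverse in the collection of Lemma 2, each $B_k$ in a search tree, and the bits $g_k$ in a dictionary on identifiers.

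After a substitution we recompute, level by level, the affected part of $B_k$ and the $O(1)$ affected records. A root is found by descending through the levels, and $[e..f)$ by two lcp queries. This takes polylogarithmic expected time. The construction works in the same way.

Old records and old symbols are kept. A predecessor search on version numbers retrieves any of them in $O(L)$ time.

**Queries.** A *probe* at level $k$ decides whether the answer is at least $\ell_k$. If it is, the probe also returns the minimum of the answer and $\ell_{k+1}$.

If a suffix is shorter than $\ell_k$, the probe is negative. Otherwise, for a suffix starting at $i$, we fetch the record with $t=\lfloor i/\ell_k\rfloor$ and read off the anchor of its first $\ell_k$ symbols. If the two offsets or roots differ, or only one root exists, the probe is negative.

Otherwise we compute how far the two texts agree to the right of the anchors, within their intervals $W$. Without roots, this is one query of Lemma 2. With a common root $Y$, the texts follow $Y^\omega$ for $d$ and $d'$ symbols, which the records give. If $d\ne d'$, they agree for $\min(d,d')$ symbols. If $d=d'$, we add one query of Lemma 2 at the two positions $f$.

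The agreement to the left is symmetric, and the two values determine the outcome of the probe.

Answers below $\ell_1=5$ are found by reading symbols. The others are found by binary search over the $O(\log n)$ levels, with $O(L)$ probes. This proves Lemma 4. ∎

## 4 Our data structure and standard operations

Let $T[0..n)$ be the string, which we also keep in an array. We first show that a phase takes $O(nL^9)$ expected time. Section 4.7 then makes the space and the construction time linear.

### 4.1 The sample and handles

Let $\rho=1/\log^{c+1}n$, with $c$ from Lemma 4. For every $0\le k\le\lceil\log n\rceil$ and $0\le t<n/2^k$, select the *block* $[t2^k..(t+2)2^k)$ independently with probability $\rho$.

A position is *sampled* if a selected block contains it, which has probability $O(\rho\log n)$. Let $U$ be the subsequence of $T$ at the sampled positions. We maintain $U$ with Lemma 4, at an expected cost of $O(n)$ per phase. An array of prefix counts maps $T$ to $U$ and tells whether an interval is entirely sampled.

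A string is *plain* if it is given as a single symbol or as a substring of a version of $U$. A *handle* for a string $X$ describes it in $O(1)$ words, in one of two ways:

- as a plain string; or
- as a substring of $Y^\omega$, where $YY$ is plain.

Later substitutions do not invalidate handles. A handle for $X$ gives one for any substring of $X$ in $O(1)$ time.

**Lemma 5.**

1. *Given handles for $X$ and $Z$, we can find $\mathrm{lcp}(X,Z)$ in $O(L^2)$ expected time.*
2. *If $Z$ has period $p$, a handle for a prefix of $Z$ of length $3p$ gives a handle for $Z$ in $O(1)$ time.*

*Proof.* (1) A string $X$ with a handle has a known period $p_X\le|X|$ such that all its substrings of length at most $p_X$ are plain. Assume $p_X\le p_Z$, and compare the first $p_X$ symbols of $X$ and $Z$. If they agree, then
$$\mathrm{lcp}(X,Z)=\min\bigl(|X|,\;p_X+\mathrm{lcp}(Z,Z[p_X..|Z|))\bigr).$$
Both strings in the last term have period $p_Z$, so one more plain comparison evaluates it.

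(2) Let $X$ be the prefix. If $X$ is plain, or is a substring of $Y^\omega$ with $|Y|\ge2p$, then the square $X[0..2p)$ is plain and gives the handle.

Otherwise $|Y|+p<|X|$. By Fine and Wilf, $X$ has period $\gcd(|Y|,p)$. Its extensions with period $|Y|$ and with period $p$ therefore coincide, and we only change the length in its handle. ∎

### 4.2 Pieces

We keep $T$ partitioned into *pieces*, each with a handle. Initially they are the $n$ single symbols. They are stored in a linked list and in a predecessor structure.

The *weight* of an interval is the number of pieces whose last position lies in it. Weight is additive, and an interval of weight $w$ meets at most $w+1$ pieces.

Suppose we have a factorization of $T[a..b)$ into $q$ strings with handles. To *rewrite* $[a..b)$ is to destroy the pieces that meet it and install these $q$ strings as pieces. The remainders outside $[a..b)$, at most two, become new pieces.

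If the interval had weight $w$, the number of pieces grows by at most $q+1-w$. When $w\ge q+2$ the number decreases, and we call the rewrite a *compaction*. This gives the following rule.

**(C)** *If two intervals spell the same string and their weights differ by at least 3, the heavier one can be compacted using the pieces of the lighter one.*

### 4.3 Tiles, classes and labels

Let $R=\Theta(L)$ be an integer, fixed in Section 4.6. For $0\le r\le R$ define
$$a_r=50(R+1-r),\qquad b_r=60(r+1),\qquad q_r=2a_r+b_r,\qquad Q=q_0+9 .$$
When $r$ increases by one, $a_r$ drops by 50, $a_r+b_r$ grows by 10, and $q_r$ drops by 40.

**Tiles and classes.** A *tile* is an interval of $T$ divided into three *zones*: a left margin, a *core*, and a right margin. Tiles may overlap. Each belongs to a *class*, and each class has a serial number and a *rank* between 0 and $R$.

The tiles with which a class is created are its *founders*. Those born into it later are its *newcomers*. An *upgrade* (Section 4.5) replaces one or two classes of rank $r$ by one class of rank $r+1$, whose founders are all their tiles. It shortens those tiles but widens their cores.

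The *home* of a tile is the piece that contained its first position when it was born. Its *slot* is the pair formed by its home and its rank at birth. Each piece keeps lists of the live tiles in its slots.

We maintain four invariants.

- **(I1)** The live tiles of a class spell the same string and are divided at the same offsets.
- **(I2)** In a live tile of rank $r$, the weights of the zones differ from $a_r,b_r,a_r$ by at most 3 each. In a founder, they exceed these values by 0 or 1.
- **(I3)** A class of rank $r$ has between $2^r$ and $4^r$ founders, and no more newcomers than founders. These counts include dead tiles.
- **(I4)** Every slot has at most four live tiles.

By (I2), a tile has weight at most $Q$. It therefore lies within its home and the next $Q$ pieces.

**Removing tiles.** Just before a rewrite, we *kill* every tile whose home is one of the destroyed pieces or one of the $Q$ pieces before them. So the text and the pieces under a live tile never change. In particular, compacting part of a tile kills it. A dead tile survives only in the counters of its class.

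At the end of each substitution and of each round of a query, we *dissolve* every class in which at least half of the founders are dead. The class is deleted, and its live tiles are *discarded*.

**Labels.** A live tile offers to each position of its core the *label*
$$(\text{rank},\ \text{serial number of the class},\ \text{offset of the position in the tile}).$$
Every position $x$ is also offered the *blank* label $(-1,0,x)$. Let $\Lambda[x]$ be the lexicographically largest label offered to $x$.

By (I1), $\Lambda[x]=\Lambda[y]$ implies $T[x]=T[y]$. By (I3), no label occurs more than $F=2\cdot4^R$ times.

We store $\Lambda$ with Lemma 3. Its segments are the maximal intervals along which the first two components are constant and the third increases by one. A segment is named by its first label and its length.

To compute an lcp on $\Lambda$, we first compare the remainders of the two current segments. If they are equal, we query Lemma 3 on the segments that follow, and then compare the first two segments with different names. This takes $O(L^2)$ expected time.

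By (I4), a tile overlaps $O(QR)=O(L^2)$ others, which are listed at nearby pieces. To add or remove a tile, we recompute $\Lambda$ on its core and replace $O(L^2)$ consecutive segments. This takes $O(L^6)$ expected time. A change to a tile is a removal followed by an addition.

### 4.4 Substitutions and longest common prefixes

To substitute position $p$, we update the array, update $U$ if $p$ is sampled, and rewrite $[p..p+1)$ with the new symbol.

An LCP query on two distinct positions advances two cursors in step. It stops as soon as it finds a mismatch or reaches the end of $T$.

A *scan* consists of $2Q+4$ steps. Each step uses Lemma 5 to compare the text at the cursors, up to the nearer end of the two current pieces. A completed scan has verified two equal intervals whose weights sum to at least $2Q+4$.

If these weights differ by at least 3, we apply (C) and call the scan *unbalanced*. Otherwise both weights exceed $Q$.

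The query repeats the following *round*, each time from the point reached so far.

1. Scan. If the scan is unbalanced, end the round.
2. Advance both cursors by their lcp in $\Lambda$, reaching positions $x$ and $y$.
3. Scan. If the scan is unbalanced, end the round.
4. Repair the labels at $x$ and $y$, as described next.

The cursors pass only over equal symbols, so the answer is correct.

**Repairing.** At step 4 we have $\Lambda[x]\ne\Lambda[y]$. By symmetry, assume $\Lambda[x]>\Lambda[y]$.

If $\Lambda[x]$ is blank, so is $\Lambda[y]$. We create a class of rank 0 with a single founder. Its core consists of $b_0$ pieces, starting with the one that contains $y$, and each margin consists of $a_0$ pieces. The two scans show that these pieces exist.

Otherwise, $\Lambda[x]$ is offered by a tile of some class $\gamma$. That tile has weight at most $Q$, while the scanned intervals on both sides of $x$ have weight more than $Q$. So it lies within the text verified in this round. Its translate $J$ by $y-x$ therefore spells the string of $\gamma$.

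We compare the weights of the zones of $J$, one by one, with those of a live founder of $\gamma$. At the first difference of 3 or more, we apply (C) and end the round. If there is none, $J$ is born as a newcomer of $\gamma$. It satisfies (I1) and (I2).

**After a birth.** Let $\gamma$ be the class of the new tile. Lemma 6 will show that the other live tiles in its slot number at most three and belong to a single class, of the same rank as $\gamma$.

If that class differs from $\gamma$, we upgrade the two classes together. Otherwise we make two checks, in this order.

*Four tiles in the slot.* Suppose the slot now holds four tiles of $\gamma$. Their starts are distinct, because a tile born on top of a live tile of its own class would contradict $\Lambda[x]>\Lambda[y]$. Let the starts be $o_1<o_2<o_3<o_4$, all in the home piece, and let $p$ be the least difference between consecutive ones.

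The tile at $o_1$ has positive weight, so it extends beyond $o_4$. The string of $\gamma$ thus has period $p$, and its prefix of length $3p\le o_4-o_1$ occurs inside one piece. Lemma 5 gives a handle for the whole string. We compact the new tile into a single piece, which kills all four tiles.

*Many newcomers.* If $\gamma$ now has as many newcomers as founders, we upgrade it alone.

### 4.5 Upgrading classes

Consider an upgrade from rank $r$, and let $q=q_{r+1}$. In each step below, we first save the handles we need. We then visit the tiles in turn, skipping those killed in the meantime. The pieces under the remaining tiles are unchanged.

**Step 1: a common string.** If one class is upgraded alone, let $K$ be its string.

Otherwise, the two classes have tiles $\tau$ and $\tau'$ that start in the same piece. Let $K$ be the string spelled by their intersection. Every live tile of either class contains $K$, at the same offset as $\tau$ or $\tau'$ does. Call the parts outside this occurrence its left and right *overhangs*.

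The weights of $\tau$ and $\tau'$ are within 9 of $q_r$. So their left overhangs have weight 0, and their right overhangs have weight at most 18. Using their pieces and (C), we compact every left overhang of weight at least 3 and every right overhang of weight at least 21.

In every surviving tile, the left overhang now has weight at most 2. The occurrence of $K$ has weight at least
$$q_r-9-2-20=q+9 .$$
Both bounds also hold when one class is upgraded alone.

**Step 2: a common division.** If no tile is alive, we skip this step. Otherwise, measure offsets from the start of $K$ and let $z_0=0$. For $j<q$, let $z_{j+1}\le|K|$ be the largest offset such that $[z_j..z_{j+1})$ lies within one piece in *some* live tile.

This factors $K[0..z_q)$ into at most $q$ strings with handles. Using them, we compact $[0..z_q)$ in every tile where it has weight at least $q+2$.

If $z_q=|K|$, this kills every tile, by Step 1. If $z_q<|K|$, maximality implies that each $[z_j..z_{j+1})$ has weight at least 1 in *every* live tile. In a survivor, these $q$ weights sum to at most $q+1$.

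**Step 3: the new class.** Each survivor is shortened to $[0..z_q)$ and divided at the offsets $z_{a_{r+1}}$ and $z_{a_{r+1}+b_{r+1}}$. By Step 2, it satisfies (I1) and the founder condition of (I2).

All the tiles of the old classes, dead or alive, count as founders of the new one. There are between $2\cdot2^r$ and $4\cdot4^r$ of them, so (I3) holds.

Apart from compactions and label changes, the upgrade takes $O(L^2)$ time, plus $O(L^2)$ per live tile.

**Retiring a class.** Suppose the new class has rank $R$ and more than half of its founders are alive. We search them for one that is entirely sampled. It gives a plain handle for the string of the class, and we compact each live tile in turn into a single piece. This kills them all.

A class of rank $R$ is therefore always dissolved at the end of the round that creates it. Between rounds, every class has rank less than $R$, a live founder, and fewer newcomers than founders.

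### 4.6 Analysis

We first prove (I4). The reason it holds is that an upgraded tile covers every position for which a tile could be born in its slot.

**Lemma 6.** *Just before a tile of rank $r$ is born, its slot has at most three live tiles, and they belong to a single class of rank $r$.*

*Proof.* Let $y$ be the position being repaired. It lies in the core of the new tile. No label of rank greater than $r$ is offered to $y$, since $\Lambda[y]$ is blank or is smaller than a label of rank $r$.

Give index 0 to the home piece, and number the following pieces consecutively. The *index* of a position is that of its piece, counting position $n$ as one more piece. The weight of $[a..b)$ is then the index of $b$ minus that of $a$. By (I2), the core of the new tile starts at index at least $a_r-3$ and ends at index at most $a_r+b_r+6$.

Suppose a live tile in the slot has been upgraded $d\ge1$ times. It is then a founder of rank $r+d$. By Step 1 of the upgrades, it starts at an index between 0 and $2d$. So its core starts at index at most
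$$2d+a_{r+d}+1=a_r-48d+1<a_r-3,$$
and ends at index at least
$$a_{r+d}+b_{r+d}=a_r+b_r+10d>a_r+b_r+6 .$$
This core contains $y$ and offers it a label of rank greater than $r$, a contradiction.

So no live tile in the slot has been upgraded. By induction over the births, a slot holds at most three such tiles between rounds, all in one class. Indeed, a second class triggers an upgrade of both classes, and a fourth tile of one class triggers a compaction that kills all four. ∎

**Independence.** Imagine an *ideal run*, in which a retiring class is simply given a handle. Number the classes in order of creation, and resolve all arbitrary choices by list order.

Every decision in this run depends on symbols of $T$, weights and labels. None depends on which handle represents a string. So its pieces, tiles and labels are determined by the initial string and the operations alone.

The real run agrees with the ideal run until a failure occurs. In particular, the tiles do not depend on the sample, and the calls to Lemmas 3 and 4 do not depend on the random choices made inside them.

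**Lemma 7.** *An ideal phase has at most $3n$ compactions, and $O(nR^2)$ births and rounds.*

*Proof.* We start with $n$ pieces. A substitution increases their number by at most two, and a compaction decreases it. So there are at most $3n$ compactions and $4n$ rewrites. Each rewrite creates $O(R)$ pieces, so $O(nR)$ pieces are ever created or destroyed.

By (I4), a rewrite that destroys $d$ pieces kills at most $4(R+1)(d+Q)$ tiles. Thus $O(nR^2)$ tiles are killed in total.

By (I3), a dissolved class discards at most four tiles per dead founder. Each killed tile is counted in at most one dissolved class, so $O(nR^2)$ tiles are discarded.

At most $4(R+1)n$ tiles are alive at the end. Hence there are $O(nR^2)$ births. Every round except the last one of each query has a compaction or a birth. ∎

**Lemma 8.** *For a suitable $R=\Theta(L)$, all the searches made by retiring classes succeed with probability $1-O(n^{-4})$.*

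*Proof.* Fix a retiring class of the ideal run. It has more than $2^{R-1}$ live tiles, all of the same length $\ell$. By (I4), each position lies in at most $\Delta=4(R+1)(Q+1)$ tiles. So the tiles split into $\Delta$ families of disjoint intervals, and one family has at least $2^{R-1}/\Delta$ members.

Let $2^{k-1}<\ell\le2^k$. A tile that starts in $[t2^k..(t+1)2^k)$ lies in the block $[t2^k..(t+2)2^k)$, and at most two disjoint tiles start there. So at least $2^{R-2}/\Delta$ different blocks contain a tile of the class.

Let $R$ be the least positive integer with $\rho\,2^{R-2}/\Delta\ge5\ln n$. Since $\Delta=O(R^2)$, we have $R=\Theta(L)$. The probability that none of those blocks is selected is at most $n^{-5}$.

Every retirement performs a compaction, so there are at most $3n$ retirements. A union bound finishes the proof. ∎

**Total time.** Each of the $O(nL^2)$ tiles is added once, upgraded at most $R$ times, and removed at most once. At $O(L^6)$ expected time per change, this costs $O(nL^9)$ and covers the other work of the upgrades.

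The scans and the query on $\Lambda$ take $O(L^3)$ expected time per round. Weighing a zone takes time proportional to its weight, plus one predecessor search. If the weight is more than $Q+2$, the zone is compacted, and we charge the time to the destroyed pieces. A rewrite takes $O(L)$ time per piece created or destroyed, and $O(Q)$ more to visit the preceding homes.

A phase, including its initialization, therefore takes $O(nL^9)$ expected time and space.

### 4.7 Linear space and construction time

We finish with a standard use of difference covers [6]. Let $t=L^9$ and
$$D=\{0,1,\dots,t-1\}\cup\{0,t,\dots,(t-1)t\}.$$
Every residue modulo $t^2$ is a difference of two elements of $D$. So for any $i$ and $j$ there is an $e<t^2$ such that $i+e$ and $j+e$ both lie in $D$ modulo $t^2$.

For each $d\in D$, cut $T[d..n)$ into *chunks* of length $t^2$, dropping an incomplete last one. Name the chunks so that two have the same name exactly when they are equal. Concatenate the $|D|$ sequences of names, with distinct separators, into a string $T'$ of length $O(n/t)$. We apply the structure above to $T'$ instead of $T$.

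The initial names come from the suffix array and LCP array of $T$, in $O(n)$ time [14]. For each name we keep a list of its chunks. A dictionary maps Karp–Rabin fingerprints [15] to names, and every lookup is verified against a listed chunk. Names that fall out of use are recycled. Renaming a chunk thus takes $O(t^2)$ expected time.

A substitution in $T$ renames at most $2t$ chunks. An LCP query compares $e$ symbols directly, makes at most one query on $T'$, and compares at most $t^2$ more symbols.

The space is $O(n+(n/t)L^9)=O(n)$. The total time is $O(n)+mL^{O(1)}$. This proves Theorem 1. ∎

## 5 Extended operations

**Collections.** We store all the strings in one array of length $\Theta(N)$. Each has free space proportional to its length on both sides. A string that exhausts its free space is copied to the unused end of the array. The array is rebuilt when it fills up or when $N$ halves.

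An insertion or deletion at either end of a string then costs $O(1)$ amortized substitutions, and so does each symbol of a new string. An `lcp` query is one query on the array, capped by the lengths of the two suffixes. It also answers `equal`, and two further accesses give the lexicographic order. Keeping reversed and mapped copies allows comparisons such as that of a DNA substring with the reverse complement of another.

**Circular strings and omega extensions.** A substring of $s^\omega$ of length at most $|s|$ is a concatenation of two substrings of $s$. The argument of Lemma 5(1) therefore reduces an LCP between suffixes of $s_1^\omega$ and $s_2^\omega$ to $O(1)$ ordinary queries. Circular substrings are a special case.

**Mismatches.** Successive LCP queries list the first $k$ mismatches between two substrings in $k(\log\log n)^{O(1)}$ time. In the expected amortized sense, this replaces the factor $\log n$ by $(\log\log n)^{O(1)}$ in both the update and the query time of [7, Thm. 3.1].

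**The remaining updates.** Insertions and deletions at arbitrary positions, together with `access`, require $\Omega(\log n/\log\log n)$ amortized time per operation [9]. The same holds for reversing substrings, since a constant number of reversals moves a symbol anywhere. It also holds for mapping substrings, since complementing suffixes of a bit vector and reading single bits solves the prefix parity problem [9]. Splits and concatenations with equality tests require $\Omega(\log n)$ time [10].

## 6 Conclusion

We have shown that a string can be maintained under substitutions, with exact LCP queries, in linear space and $(\log\log n)^{O(1)}$ time per operation. The complexity of this problem is thus polynomially related to that of predecessor search, and exponentially smaller than that of general dynamic strings.

Our bounds are expected and amortized, and we have not tried to make the constants or the exponent small. We leave open whether $O(\log\log n)$ time is possible, and whether similar bounds hold in the worst case or deterministically. For insertions and deletions at arbitrary positions, the gap between $\log n/\log\log n$ and $\log n$ remains.
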